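# Large deviations for the one-dimensional Kipnis–Marchioro–Presutti model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the full dynamical large deviation principle for the Kipnis–Marchioro–Presutti model of heat conduction on a ring, jointly for the energy and the current. The rate function is the one predicted by macroscopic fluctuation theory and derived formally by Bertini, Gabrielli and Lebowitz in 2005. The initial state may be in equilibrium, or deterministic with any finite measure as its profile. Previously only a lower bound at smooth positive paths was known.

## 1. Introduction

### 1.1 The problem and previous results

In the Kipnis–Marchioro–Presutti (KMP) model [KMP], each site $i\in\mathbb Z/N\mathbb Z$ carries an energy $\eta_i\ge0$. Each bond $\{i,i+1\}$ rings at rate $2N^2$, and the energy $\eta_i+\eta_{i+1}$ is then split uniformly at random between its two sites. The empirical measure $\pi^N_t=N^{-1}\sum_i\eta_i(t)\delta_{i/N}$ on $\mathbb T=\mathbb R/\mathbb Z$ typically follows the heat equation.

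Macroscopic fluctuation theory [BDGJL] predicts a large deviation principle (LDP) on $[0,T]$, with speed $N$ and dynamical cost
$$\mathcal J(\pi)=\frac14\inf\Big\{\iint g^2\,dx\,dt:\ \partial_t\rho=\partial_x^2\rho-\partial_x(\rho g)\Big\}.$$
Here $\mathcal J(\pi)=\infty$ unless $\pi$ is weakly continuous and has a density $\rho\in L^2([0,T]\times\mathbb T)$. Some references use the clock rate $N^2$, which only rescales time.

The following was known.

* Bertini, Gabrielli and Lebowitz [BGL] derived this functional formally, for the chain with reservoirs. Peletier, Redig and Vafayi [PRV] also derived it formally. It underlies many computations in physics, such as [BSM].
* Heydecker [H] recently proved the lower bound at smooth, strictly positive paths, on the torus in any dimension and starting from equilibrium. He showed that discontinuous paths have finite cost in dimensions $d\ge2$, so the prediction as stated above fails there. In $d=1$ he constructed finite-cost paths that become singular at one time. He left open the matching bounds in $d=1$.
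* Matching bounds are known for exclusion processes [KOV, QRV, BLM, BL] and for zero-range processes [FG, FGH]. Those methods do not cover the quadratic mobility $\rho^2$.

### 1.2 Results

We record the current through heights $X_i$, $i\in\mathbb Z$, with $X_i-X_{i-1}=\eta_i/N$. Thus $X_{i+N}=X_i+m$, where $m=\pi^N(\mathbb T)$ is the conserved mass. When $\{i,i+1\}$ rings, $X_i$ is resampled uniformly in $[X_{i-1},X_{i+1}]$, and its periodic copies move with it. This is a random average process in the sense of [FF]. The net energy that has crossed the bond by time $t$ is $N(X_i(0)-X_i(t))$. Put
$$F^N_t(x)=X_{\lfloor Nx\rfloor}(t),\qquad\text{so that}\qquad \partial_xF^N_t=\pi^N_t .$$

Let $\mathcal H$ be the set of nondecreasing $f:\mathbb R\to\mathbb R$, modulo a.e. equality, for which $f(x+1)-f(x)$ is a constant $m(f)$. We use the norm $\|f\|=\int_0^1|f|+|m(f)|$. Closed bounded subsets of $\mathcal H$ are compact by Helly's theorem. For paths, write $\|F\|_*=\sup_{t\le T}\|F_t\|$.

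A path $F$ in $\mathcal H$ is *admissible* if it is continuous, has constant mass, and $\rho:=\partial_xF\in L^2([0,T]\times\mathbb T)$. A *control* for $F$ is a function $g\in L^2([0,T]\times\mathbb T)$ such that, in distributions,
$$\partial_tF=\partial_x^2F-\rho g .$$
Let $I(F)$ be the infimum of $\frac14\iint g^2$ over all controls, and let $I(F)=\infty$ if $F$ is not admissible. In terms of the current $j=-\partial_tF$, this is $\frac14\iint(j+\partial_x\rho)^2/\rho^2$.

**Theorem 1.** *Suppose the initial states are deterministic and $F^N_0\to f$ in $\mathcal H$. Then $F^N$ satisfies the LDP in the Skorokhod space $D([0,T],\mathcal H)$ with speed $N$. The rate function is good. It equals $I(F)$ if $F_0=f$, and $\infty$ otherwise.*

**Corollary 2.** *Suppose $\pi^N_0$ satisfies an LDP in the weak topology, with speed $N$ and good rate function $\mathcal S$. Then $\pi^N$ satisfies the LDP in $D([0,T],\mathcal M_+(\mathbb T))$ with good rate function $\mathcal S(\pi_0)+\mathcal J(\pi)$.*

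The corollary covers deterministic data converging to any finite measure, including atoms and vacuum. It also covers equilibrium, where the $\eta_i(0)$ are independent exponentials of mean $\theta$. In that case $\mathcal S(\gamma)=\gamma(\mathbb T)/\theta-1-\int\log(\gamma_{\rm ac}/\theta)$ by [PRV, Theorem 1], where $\gamma_{\rm ac}$ is the density of the absolutely continuous part of $\gamma$.

The upper bound, the lower bound at all paths, the joint statement with the current, and the deterministic initial data are new. We do not treat boundary reservoirs.

The lower bound rests on an approximation theorem. Call an admissible path *regular* if it is smooth with $\rho>0$ for $t\in(0,T]$, and solves the heat equation on some interval $[0,t_0]$ with $t_0>0$.

**Theorem 3.** *If $I(F)<\infty$ and $\rho\ge\varepsilon>0$, there are regular paths $F^{(n)}$ with $F^{(n)}_0=F_0$, $\|F^{(n)}-F\|_*\to0$ and $\limsup_nI(F^{(n)})\le I(F)$.*

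### 1.3 Method

The usual superexponential replacement argument meets a real obstruction. In equilibrium, with probability at least $e^{-CN}$, one site holds energy of order $N$ for a time $1/N$. This contributes order one to $\int N^{-1}\sum_i\eta_i^2\,dt$, and the contribution is lost under coarse-graining. In addition, $I$ is not convex and its finite-cost paths can be unbounded.

We adapt two ideas that Bouley and Landim [BL] use for exclusion processes.

The first is their proof that finite-cost paths are absolutely continuous in time [BL, Proposition 4.11]. Multiplying the test function by a large constant $A$ bounds the variation on a small set of times by $\mathrm{cost}/A$ plus a small error. We prove such a bound for KMP, with an error proportional to the sum of the square roots of the lengths of the time intervals. The times at which atoms occur form a set small enough to be discarded in this way. At the remaining times, an explicit corrector performs the replacement.

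The second is that convex combinations of paths can be estimated directly, even when the rate function is not convex [BL, Lemma 6.3]; see also [QRV, BLM]. We mix with a zero-cost solution to remove vacuum. To remove concentrations, we join two profiles by a convex combination whose weights are travelling fronts.

## 2. Preliminaries

**Variational formula.** For admissible $F$, the function $\tilde F=F-mx$ is periodic. For smooth $\phi$ on $[0,T]\times\mathbb T$, set
$$\ell_F(\phi;[s,t])=\int\tilde F_t\phi_t-\int\tilde F_s\phi_s-\int_s^t\!\!\int\tilde F\,(\partial_r+\partial_x^2)\phi\,dx\,dr .$$
Extend this additively to finite unions of intervals, and put
$$J_\phi(F)=\ell_F(\phi;[0,T])-\iint\rho^2\phi^2 .$$
For any control $g$,
$$J_\phi(F)=\frac14\iint g^2-\iint(g/2+\rho\phi)^2.\tag{1}$$
Conversely, if $\sup_\phi J_\phi(F)=a<\infty$, then $|\ell_F(\phi;[0,T])|\le2\sqrt a\,\|\rho\phi\|_{L^2}$. The Riesz theorem then gives a control with $\frac14\iint g^2\le a$. Hence $I(F)=\sup_\phi J_\phi(F)$, and an optimal control exists when this is finite.

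**Chain rule.** Suppose $U$ is bounded, belongs to $C([0,T];L^1(\mathbb T))\cap L^2(0,T;H^1(\mathbb T))$, and $\partial_tU-\partial_x^2U=b\in L^1$. Let $\psi$ be $C^2$ on a closed interval containing the values of $U$. Convolution in $x$ gives
$$\frac d{dt}\int\psi(U)=-\int\psi''(U)(\partial_xU)^2+\int\psi'(U)\,b.\tag{2}$$

**Martingales.** Let $L$ be the generator. The jump $\Delta_i$ of $X_i$ is uniform on $[-\eta_i/N,\eta_{i+1}/N]$. Therefore
$$LX_i=N^2(X_{i+1}-2X_i+X_{i-1}),\qquad N^2\,\mathbb E\Delta_i^2=q_i:=\tfrac13(\eta_i^2-\eta_i\eta_{i+1}+\eta_{i+1}^2).$$
Sums over $i$ run over one period. We write $Q=N^{-1}\sum_i\eta_i^2$ and $\tilde X_i=X_i-mi/N$.

For a function $V(t,X)$, let $\nabla_iV$ be its jump when $X_i$ is updated, and set
$$\mathcal RV=2N^2\sum_i\mathbb E\big[e^{\nabla_iV}-1-\nabla_iV\big]\ge0 .$$
Define
$$\mathcal Y_N(V;[s,t])=\frac1N\Big(V(t,X(t))-V(s,X(s))-\int_s^t(\partial_rV+LV+\mathcal RV)\,dr\Big),$$
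and extend additively to finite unions $S$ of intervals. If $V$ has bounded jumps, the exponential martingale gives $\mathbb Ee^{N\mathcal Y_N(V;S)}=1$. If $|\Delta_i|\le\mu$ and $|\nabla_iV|\le b|\Delta_i|$ for all $i$, then
$$\mathcal RV\le b^2e^{b\mu}NQ.\tag{3}$$

For $V=\sum_i\phi_i\tilde X_i$ with $\phi_i=\phi(t,i/N)$, write $\Xi_N(\phi;S)=\mathcal Y_N(V;S)$. In this case, when all $|\Delta_i|\le\mu$,
$$e^{-\mu\|\phi\|_\infty}\sum_i\phi_i^2q_i\le\mathcal RV\le e^{\mu\|\phi\|_\infty}\sum_i\phi_i^2q_i.\tag{4}$$

## 3. A short-time estimate

The next lemma shows that it is expensive to press a block of heights down towards a level that they do not cross.

**Lemma 4.** *Let $2\le n\le N$, $k\in\mathbb Z$ and $c\in\mathbb R$. Put $\chi_i=\frac14\sin^2(\pi(i-k)/n)$ and*
$$\Psi=\prod_{k<i<k+n}(X_i-c)^{-\chi_i}.$$
*On $\{X_k>c\}$ we have $L\Psi\le C_0N^2n^{-1}\Psi$, where $C_0$ is an absolute constant.*

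*Proof.* For $k<i\le k+n$, let
$$p_i=\Big(\frac{X_{i-1}-c}{X_i-c}\Big)^{1/2},\qquad z_i=\frac{1-p_i}{1+p_i}\in[0,1).$$
An update at $i$, with $k<i<k+n$, multiplies $X_i-c$ by a variable $Y$ that is uniform on $[p_i^2,p_{i+1}^{-2}]$. Direct integration gives
$$\mathbb EY^{-1/2}=\frac{2p_{i+1}}{1+p_ip_{i+1}}=\frac{(1+z_i)(1-z_{i+1})}{1+z_iz_{i+1}}\le1+z_i-z_{i+1}.$$

The range of $Y$ has length at least $z_i+z_{i+1}$. So $|Y-1|\ge(z_i+z_{i+1})/4$ with probability at least $1/2$. It follows that $\mathbb E(Y^{-1/4}-1)^2\ge2c_1(z_i^2+z_{i+1}^2)$ for an absolute $c_1>0$.

Since $4\chi_i\le1$, concavity gives
$$Y^{-\chi_i}-1\le4\chi_i(Y^{-1/4}-1)=2\chi_i\big[(Y^{-1/2}-1)-(Y^{-1/4}-1)^2\big].$$
Take expectations and sum by parts, using $\chi_k=\chi_{k+n}=0$:
$$\frac{L\Psi}{\Psi}\le2N^2\sum_{i=k+1}^{k+n}\big[2(\chi_i-\chi_{i-1})z_i-4c_1(\chi_i+\chi_{i-1})z_i^2\big].$$
Maximising over each $z_i$ bounds the right side by $c_1^{-1}N^2\sum_i(\sqrt{\chi_i}-\sqrt{\chi_{i-1}})^2\le C_0N^2/n$. ∎

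**Lemma 5.** *For $A,M\ge1$ there is $\kappa=\kappa(A,M)>0$ with the following property. For each $d\in(0,1]$ and all large $N$, uniformly over initial states of mass at most $M$,*
$$\mathbb P\Big(\sup_{t\le\kappa d^2}\|F^N_t-F^N_0\|\ge d\Big)\le e^{-ANd}.$$

*Proof.* Define $\delta$ by $\frac18\log\frac1{2\delta}=C_0+24AM$. Put $l=\delta d/(32M)$ and $\kappa=(\delta/(32M))^2$, so that $\kappa d^2=l^2$.

Let $\sigma$ be the first time the distance is at least $d$, and suppose $\sigma\le l^2$. The dynamics is invariant under $X_i\mapsto-X_{-i}$. At the cost of a factor 2, we may therefore assume
$$\sum_i(X_i(0)-X_i(\sigma))_+\ge Nd/2 .$$
Let $\underline X_i=\min_{t\le\sigma}X_i(t)$. This sequence is nondecreasing and increases by $m$ over a period.

For $t\le\sigma$, the periodic sequence $X_i(t)-X_i(0)$ has oscillation at most $M$ and mean absolute value at most $d+M/N$. Hence $0\le X_i(0)-\underline X_i\le3M$.

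Fix a partition $0=k_0<k_1<\dots=N$ into blocks of lengths $n_r=k_{r+1}-k_r\in[lN,2lN]$. Put $u_r=X_{k_r}(0)-\underline X_{k_r}$. Monotonicity gives
$$\sum_rn_ru_r\ge Nd/2-2lNM .$$
Call block $r$ *flat* if
$$u_r\ge d/8\qquad\text{and}\qquad\underline X_{k_{r+1}}-\underline X_{k_r}\le\delta u_r .$$
The other blocks contribute at most $Nd/8+2lNM/\delta$ to the sum. Thus $\sum_{\rm flat}n_ru_r\ge Nd/4$, and so
$$\sum_{\rm flat}n_r\ge Nd/(12M).\tag{5}$$

For a flat block, choose $c_r\in X_{k_r}(0)+\frac{\delta d}8\mathbb Z$ with $0<\underline X_{k_r}-c_r\le\delta d/8$. Then $X_{k_r}>c_r$ up to time $\sigma$. Initially $X_i-c_r\ge u_r$ throughout the block. At a time $t_r\le\sigma$ when $X_{k_{r+1}}$ attains its minimum, $X_i-c_r\le2\delta u_r$ throughout the block.

Let $\Psi_r$ be the function of Lemma 4 for this block and level, and set
$$M^r_t=e^{-C_0N^2t/n_r}\,\Psi_r(t)/\Psi_r(0).$$
Since $\sum_i\chi_i=n_r/8$ and $N^2t_r\le n_r^2$, we get $M^r_{t_r}\ge e^{24AMn_r}$.

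Now fix a deterministic family of blocks satisfying (5), together with levels $c_r$. Stop each $M^r$ when it reaches $e^{24AMn_r}$ or when $X_{k_r}\le c_r$. By Lemma 4, the stopped processes are positive supermartingales. They have finite variation and no common jumps, so their product is also a supermartingale. By (5), they all reach their targets with probability at most $e^{-2ANd}$.

The number of possible families and levels is bounded independently of $N$. A union bound completes the proof. ∎

**Proposition 6.** *For $A,M\ge1$ there is a constant $K_A$, depending also on $M$ and $T$, with the following property. For each $\tau\in(0,T]$ and all large $N$, uniformly over initial states of mass at most $M$,*
$$\mathbb E\exp\Big(AN\sup_{t\le\tau}\|F^N_t-F^N_0\|\Big)\le e^{K_AN\sqrt\tau}.$$

*Proof.* Take $d=\sqrt{\tau/T}$ and $\kappa=\kappa(4A,M)$. Let $\sigma_0=0$, and let $\sigma_{k+1}$ be the first time after $\sigma_k$ at which the distance from $F^N_{\sigma_k}$ is at least $d$.

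If $\sigma_k\le\tau$, at most $T/\kappa$ of the first $k$ durations exceed $\kappa d^2$. Lemma 5 and the strong Markov property give
$$\mathbb P(\sigma_k\le\tau)\le2^ke^{-4ANd(k-T/\kappa)}.$$
On $\{\sigma_k\le\tau<\sigma_{k+1}\}$ the supremum is at most $2d(k+1)$, provided $N\ge M/d$. Summing over $k$ bounds the expectation by $2e^{ANd(2+4T/\kappa)}$ for large $N$. ∎

## 4. The upper bound

**Proposition 7.** *Along a sequence $N\to\infty$, let the initial states be deterministic with $F^N_0\to f$. Let $\mathcal E_N$ be events with $\liminf N^{-1}\log\mathbb P(\mathcal E_N)\ge-a>-\infty$, and let $\phi_0$ be smooth. Then one can choose an outcome in each $\mathcal E_N$ so that, along a subsequence, $\|F^N-F\|_*\to0$ for a path $F$ with*
$$F_0=f,\qquad I(F)\le a,\qquad\limsup_N\Xi_N(\phi_0;[0,T])\le J_{\phi_0}(F).$$

Taking $\mathcal E_N=\{F^N\in\mathcal C\}$ for a closed set $\mathcal C$ gives the upper bound in Theorem 1.

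*Proof.* Let $M\ge1$ bound the masses. Let $\mathcal G_n$ be the partition of $[0,T]$ into $n$ closed intervals of length $\tau=T/n$. A *grid set* is a union of intervals from some $\mathcal G_n$. Fix a countable set $\mathcal T$ of smooth functions that contains $\phi_0$ and is dense in $C^2([0,T]\times\mathbb T)$.

**Step 1: choice of outcomes.** Consider countably many sequences of random variables $Y^{(j)}_N$ with $\mathbb Ee^{NY^{(j)}_N}\le1$ for $N\ge N_j$. By Markov's inequality and a union bound, $\mathcal E_N$ contains an outcome at which
$$e^{NY_N^{(j)}}\le N^2/\mathbb P(\mathcal E_N)\qquad\text{for all }j\le N\text{ with }N_j\le N.$$
At these outcomes,
$$\limsup_NY^{(j)}_N\le a\qquad\text{for every }j.\tag{6}$$
The variables used below are indexed by integers, rationals, finite families of grid intervals and elements of $\mathcal T$. We include all of them in advance. The rest of the proof is deterministic.

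**Step 2: compactness.** For an interval $J$, put $\omega^N(J)=\sup_{t\in J}\|F^N_t-F^N_{\min J}\|$. Let $A\in\mathbb N$ and $\mathcal B\subset\mathcal G_n$. By Proposition 6 and the Markov property, (6) applies to $A\sum_{J\in\mathcal B}\omega^N(J)-K_A|\mathcal B|\sqrt\tau$. Therefore
$$\limsup_N\sum_{J\in\mathcal B}\omega^N(J)\le\frac{a+K_A|\mathcal B|\sqrt\tau}{A}.\tag{7}$$
Taking $|\mathcal B|=1$, with $A$ large and then $n$ large, gives asymptotic equicontinuity. By the Arzelà–Ascoli argument, a subsequence converges uniformly to a continuous path $F$ of constant mass. Its oscillations $\omega(J)$ also satisfy (7). Write $\pi_t=\partial_xF_t$.

**Step 3: an $L^2$ bound.** We use the discrete $H^{-1}$ norm, a standard device (cf. [KL, Chapter 5]). Let $V=\sum_i(\tilde X_i-\bar X)^2$, where $\bar X$ is the mean of the $\tilde X_i$. Then $0\le V\le NM^2$ and $|\nabla_iV|\le3M|\Delta_i|$. Summation by parts gives
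$$LV\le-2\sum_i(\eta_i-m)^2+2\sum_iq_i\le-\tfrac23NQ+2NM^2 .$$
By (3), $\mathcal R(\lambda V)\le\lambda NQ/3$ for a small $\lambda=\lambda(M)>0$. Applying (6) to $\mathcal Y_N(\lambda V;[0,T])$ yields
$$\limsup_N\int_0^TQ\,dt\le C_1=C_1(a,M,T).\tag{8}$$
By weak compactness in $L^2$, the path $F$ is admissible.

**Step 4: the times with atoms are negligible.** For rational $\delta\in(0,1)$, let $\mathcal K_\delta$ be the set of times at which $\pi_t$ has an atom of mass at least $\delta$. It is compact by continuity, and Lebesgue-null because $\rho\in L^2$. Let $\mathcal B_n$ be the set of intervals of $\mathcal G_n$ that meet $\mathcal K_\delta$. Their total length tends to 0. We claim that
$$|\mathcal B_n|\sqrt\tau\to0.\tag{9}$$

Fix $D>K_1$. By (7) with $A=1$, at most $a/((D-K_1)\sqrt\tau)$ intervals have $\omega(J)>D\sqrt\tau$.

Let $J\in\mathcal B_n$ be any other interval. At some time in $J$ there is an atom of mass at least $\delta$, at a point $x_0$. Put $r=4D\sqrt\tau/\delta$, which is below $1/2$ for large $n$. For every $t\in J$,
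$$\pi_t([x_0-r,x_0+r])\ge\frac1r\int_{x_0}^{x_0+r}F_t-\frac1r\int_{x_0-r}^{x_0}F_t\ge\delta-\frac{2D\sqrt\tau}r=\frac\delta2 .$$
By Cauchy–Schwarz, $\int_J\int\rho^2\ge\delta^3\sqrt\tau/(32D)$. Hence
$$|\mathcal B_n|\sqrt\tau\le\frac a{D-K_1}+\frac{32D}{\delta^3}\int_{\bigcup\mathcal B_n}\int\rho^2 .$$
Letting $n\to\infty$ and then $D\to\infty$ proves (9).

By (7) and (9), $\limsup_n\sum_{J\in\mathcal B_n}\omega(J)\le a/A$ for every $A$. So this sum tends to 0. Let $S_n$ be the union of the intervals in $\mathcal G_n\setminus\mathcal B_n$. Since $|\ell_F(\phi;J)|\le C_{\phi,F}(\omega(J)+|J|)$, we obtain
$$\ell_F(\phi;S_n)\to\ell_F(\phi;[0,T]).\tag{10}$$

**Step 5: replacement away from atoms.** Let $S$ be a grid set disjoint from $\mathcal K_\delta$. Let $w=\phi^2/\|\phi\|_\infty^2$ with $0\ne\phi\in\mathcal T$, and write $w_i=w(t,i/N)$. We show that
$$\limsup_N\Big|\int_S\frac1N\sum_iw_iq_i\,dt-\int_S\int w\rho^2\Big|\le C_2\delta,\qquad C_2=a+9e^3C_1.\tag{11}$$

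Take a small rational $\epsilon>0$. Put $k_0=\lfloor\epsilon N\rfloor$ and $\mu=\max_i(X_{i+k_0}-X_i)$, so that $|\Delta_i|\le\mu$. For all small $\epsilon$ and then all large $N$, we have $\mu\le\delta$ throughout $S$. Otherwise, compactness and uniform convergence would produce a time in $S\cap\mathcal K_\delta$.

For $1\le k\le k_0$, let $Z_i=X_{i+k}-X_i$ and $V_k=\sum_iw_iZ_i^2$. We have $L(Z_i^2)=2Z_iLZ_i+2q_i+2q_{i+k}$. Summation by parts gives
$$LV_k=\sum_iN^2(w_{i+1}-2w_i+w_{i-1})Z_i^2-\sum_i(w_i+w_{i-1})(\eta_{i+k}-\eta_i)^2+2\sum_iw_i(q_i+q_{i+k}).$$
Here $\sum_iZ_i^2\le kM^2$, and shifting the index of $w$ by at most $k+1$ changes it by $O(\epsilon)$. Thus
$$LV_k=4\sum_iw_i(\eta_i\eta_{i+k}-\eta_i^2+q_i)+O_w(\epsilon N(1+Q)).$$
Up to an error of the same size, $\sum_iw_i(2\eta_i^2-\eta_i\eta_{i+1})=3\sum_iw_iq_i$. Define
$$V=\frac14\Big(V_1+\frac1{k_0}\sum_{k=1}^{k_0}V_k\Big),\qquad\bar\eta_i=\frac1{k_0}\sum_{k=1}^{k_0}\eta_{i+k}.$$
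Then
$$LV=\sum_iw_i(\eta_i\bar\eta_i-q_i)+O_w(\epsilon N(1+Q)).$$

Moreover, $|V|+|\partial_tV|=O_w(\epsilon N)$ and $|\nabla_iV|\le3\mu|\Delta_i|$. By (3), $\mathcal R(\pm V/\delta)\le9e^3NQ$ on $S$. Apply (6) to $\mathcal Y_N(\pm V/\delta;S)$ and use (8):
$$\limsup_N\Big|\int_S\frac1N\sum_iw_i(\eta_i\bar\eta_i-q_i)\,dt\Big|\le C_2\delta+O_{w,S}(\epsilon).$$

For a.e. $t$ the function $F_t$ is continuous, so the monotone functions $F^N_t$ converge to it locally uniformly. By bounded convergence,
$$\int_S\frac1N\sum_iw_i\eta_i\bar\eta_i\,dt\to\int_S\int w(t,x)\rho(t,x)\,\frac1\epsilon\int_x^{x+\epsilon}\rho(t,y)\,dy\,dx\,dt .$$
Since $\rho\in L^2$, letting $\epsilon\to0$ proves (11).

**Step 6: conclusion.** Let $\phi\in\mathcal T$ and $b=\|\phi\|_\infty$. The terms of $\Xi_N(\phi;S)$ other than $\mathcal RV$ converge to $\ell_F(\phi;S)$. By (4), (6) and (11),
$$\ell_F(\phi;S_n)-e^{b\delta}\Big(\iint\phi^2\rho^2+C_2b^2\delta\Big)\le a .$$
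Let $n\to\infty$ using (10), and then let $\delta\to0$. This gives $J_\phi(F)\le a$ for all $\phi\in\mathcal T$. Hence $I(F)\le a$.

Finally, discarding $\mathcal RV\ge0$ outside $S_n$ gives
$$\limsup_N\Xi_N(\phi;[0,T])\le\ell_F(\phi;[0,T])-e^{-b\delta}\Big(\int_{S_n}\int\phi^2\rho^2-C_2b^2\delta\Big).$$
In the same limits, the right side tends to $J_\phi(F)$. ∎

## 5. Proof of Theorem 3

This section is deterministic. Unless stated otherwise, $C$ denotes an absolute constant.

An admissible path on a time interval has *finite action* if $\rho$ is bounded below by a positive constant, $\partial_x\log\rho\in L^2$, and $\partial_tF=-\rho v$ with $v\in L^2$. Its action is $\int e(t)\,dt$, where
$$e(t)=\int\big(v^2+(\partial_x\log\rho)^2\big)\,dx .$$
Its control is $g=v+\partial_x\log\rho$. So its cost is at most half its action.

### 5.1 Finite cost implies finite action

**Lemma 8.** *If $I(F)<\infty$ and $\rho\ge\varepsilon>0$, then $F$ has finite action.*

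*Proof.* Let $g$ be a control. For $0<r\le1$, put $Z=F_t(x+r)-F_t(x)\in[\varepsilon r,m]$ and
$$\Lambda(t,r)=\int\log\frac Zr\,dx,\qquad\alpha=\frac{\rho(x)}Z-\frac1r,\qquad\beta=\frac{\rho(x+r)}Z-\frac1r .$$
Then $\partial_x\log Z=\beta-\alpha$. Also $\log\varepsilon\le\Lambda\le\log m$, the upper bound by Jensen's inequality. By (2),
$$\partial_t\Lambda=\int(\beta-\alpha)^2+\int\big(g(x)\alpha-g(x+r)\beta\big).$$
Consequently,
$$\iint(\beta-\alpha)^2\le\log\frac m\varepsilon+\iint g^2+\frac12\iint(\alpha^2+\beta^2).\tag{12}$$

Fix a time with $\rho_t\in L^2$. Differentiation in $r$ gives
$$\partial_r\Lambda=\int\beta=\int\alpha,\qquad\partial_r(r^2\partial_r\Lambda)=-r^2\int\alpha\beta .$$
For $0<s\le1/2$ and $0<r<2s$, let $b(r)=\int_{\max(r,s)}^{2s}y^{-2}dy$. Since $r^2\partial_r\Lambda=O(r)$ as $r\to0$, integration by parts yields
$$-\int_0^{2s}r^2b(r)\int\alpha\beta\,dx\,dr=\Lambda(t,2s)-\Lambda(t,s)\ge0 .$$
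The last inequality is the concavity of the logarithm.

Average over $r$ with the probability density proportional to $r^2b(r)$. By the last display, the average of $\iint(\alpha^2+\beta^2)$ is at most that of $\iint(\beta-\alpha)^2$. Both are finite, since $\rho\in L^2$ and $Z\ge\varepsilon r$. By (12), the latter average is at most $2\log(m/\varepsilon)+2\iint g^2$.

Hence $\partial_x\log(Z/r)$ is bounded in $L^2$ along a sequence $r\to0$. Since $\log(Z/r)\to\log\rho$ in $L^2$, we get $\partial_x\log\rho\in L^2$. Take $v=g-\partial_x\log\rho$. ∎

### 5.2 A quantity controlled by the action

Let $f_0,f_1\in\mathcal H$ have equal mass and densities $\rho_0,\rho_1$ with $\log\rho_0,\log\rho_1\in H^1(\mathbb T)$. For $0<R\le1$, put
$$W=f_0-f_1,\qquad k=|(\log\rho_0)'|+|(\log\rho_1)'|,\qquad\xi=\Big(\frac{W^2/R^2+(\rho_0-\rho_1)^2}{\rho_0\rho_1}\Big)^{1/2},$$
and define
$$B_R(f_0,f_1)=\int_{\mathbb T}\big(\log(1+\xi^2)+R^2k^2\big)\,dx .$$

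**Lemma 9.** *If a path of finite action $E$ joins $f_0$ to $f_1$ in time $R^2$, then*
$$B_R(f_0,f_1)\le C\Big(E+R^2\int k^2\Big).$$

*Proof.* Put $W_t=f_0-F_t$ and $Z_t(x)=F_t(x+R)-F_t(x)$. Let $Z^0,Z^1$ be the initial and final values of $Z_t$. Define
$$D^2=(Z^0)^2+W_t(x)^2+W_t(x+R)^2\ge Z_t^2/3,\qquad\Phi(t)=\int\log\frac{D^2}{(Z^0)^2}\,dx .$$
Since $\partial_tW_t=\rho v\in L^1$ and $Z^0$ is bounded below, $\Phi$ is absolutely continuous, with
$$\Phi'=2\int\frac{(W_t\rho v)(x)+(W_t\rho v)(x+R)}{D^2}\,dx .$$

Let $\mathsf M$ be the uncentred Hardy–Littlewood maximal function of $\partial_x\log\rho_t$. Integrating the inequality $\rho_t(x+y)\ge\rho_t(x)e^{-|y|\mathsf M(x)}$ gives
$$\frac{\rho_t(x)}{Z_t(x)}\le\frac1R+\mathsf M(x),\qquad\frac{\rho_t(x+R)}{Z_t(x)}\le\frac1R+\mathsf M(x+R).$$
Both $W_t(x)^2/D^2$ and $W_t(x+R)^2/D^2$ are at most $\min\{1,\log(D^2/(Z^0)^2)\}$. The $L^2$ maximal inequality therefore yields
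$$\Phi'\le C\|v_t\|_{L^2}\big(R^{-1}\sqrt\Phi+\|\partial_x\log\rho_t\|_{L^2}\big)\le R^{-2}\Phi+Ce(t).$$
By Gronwall's lemma, $\Phi(R^2)\le CE$.

Apply this also to the time-reversed path. With $y^2=(W(x)^2+W(x+R)^2)/(Z^0Z^1)$, the two bounds give
$$\int\log(1+y^2)\le CE .$$

Let $K(x)=\int_x^{x+R}k$, so that $\int K^2\le R^2\int k^2$. Let $z=|\log(Z^0/Z^1)|$. Then
$$Z^0Z^1\le e^KR^2\rho_0\rho_1,\qquad|\log(\rho_0/\rho_1)|\le z+K,\qquad2\sinh(z/2)\le\sqrt2\,|y| .$$
The last two inequalities give
$$\frac{|\rho_0-\rho_1|}{\sqrt{\rho_0\rho_1}}\le2\sinh\frac{z+K}2\le e^{K/2}(\sqrt2\,|y|+K).$$
Hence $\xi^2\le5e^K(y^2+K^2)$. Treating $K\le1$ and $K>1$ separately, we get $\log(1+\xi^2)\le C(\log(1+y^2)+K^2)$. Integration proves the lemma. ∎

### 5.3 Bridges with bounded density

**Lemma 10.** *There is an absolute $R_0>0$ with the following property. If $R\le R_0$ and $B:=B_R(f_0,f_1)\le1$, then some path from $f_0$ to $f_1$ in time $R^2$ has action at most $CB$. Moreover, $F_t(x)$ lies between $f_0(x)$ and $f_1(x)$, and*
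$$\tfrac12\min(\rho_0,\rho_1)\le\rho\le e^{C(1+B/R)}(\rho_0+\rho_1).$$

*Proof.* Divide $x$ and the heights by $R$, and divide $t$ by $R^2$. The densities are unchanged, and the action is divided by $R$. We now work for $t\in[0,1]$ on a circle of length $1/R$, with
$$\xi^2=\frac{W^2+W'^2}{\rho_0\rho_1},\qquad\int\big(\log(1+\xi^2)+k^2\big)=B/R .$$
Put $\rho^*=\rho_0+\rho_1$, $\rho_*=\min(\rho_0,\rho_1)$ and
$$A=4+\xi^2=\frac{W^2+(\rho^*)^2}{\rho_0\rho_1},\qquad\hat\xi=\frac\xi{\sqrt A}\le1 .$$
The definitions, together with $|W'|\le\rho^*$, give
$$\sqrt{W^2+(\rho^*)^2}\le A\rho_*,\qquad\sqrt{W^2+W'^2}\le A\rho_*\hat\xi,\qquad\hat\xi^2\le\log(1+\xi^2),\qquad|(\log A)'|\le1+3k.\tag{13}$$

**Step 1: an adapted partition of unity.** Fix a smooth $\chi\ge0$ supported in $(-1,1)$ with $\sum_{i\in\mathbb Z}\chi(\cdot-i)=1$. Fix $c_0\in(0,1]$ with $4c_0\|\chi'\|_\infty\le1$.

Jensen's inequality gives $\int A^{-1}\ge e^{-B}/(4R)$. For small $R_0$, we can therefore choose $c\in[c_0/2,c_0]$ so that $n=c\int A^{-1}$ is an integer at least 3. For $i\in\mathbb Z/n\mathbb Z$, set
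$$\sigma(x)=c\int_0^xA^{-1},\qquad\chi_i=\chi(\sigma-i),\qquad J_i=\{|\sigma-i|<1\},$$
where $\sigma$ is read modulo $n$. Each point lies in at most two of the arcs $J_i$, and
$$\sum_i|\chi_i'|\le\frac1{2A},\qquad\sum_i|\chi_i''|\le\frac{C(1+k)}A.\tag{14}$$

Let $b_i=\int_{J_i}(\log(1+\xi^2)+k^2)$ and $u_i=1+b_i$. Since $\int_{J_i}A^{-1}=2/c$, we have $|J_i|\ge8$. Jensen's inequality on $J_i$ gives $|J_i|\log(c|J_i|/8)\le b_i$. Hence $|J_i|\log|J_i|\le Cu_i$. Using also $|J_i|\log(u_i/|J_i|)\le u_i$ and (13), we obtain
$$|J_i|\le Cu_i,\qquad\sup_{J_i}\log(u_iA)\le Cu_i,\qquad\int_{J_i}\log(u_iA)\le Cu_i.\tag{15}$$

**Step 2: a front on each arc.** Fix $i$ and a point $x_i\in J_i$, and write $u=u_i$. On $(0,1)\times J_i$, define
$$\Sigma=\sqrt{u^2W^2+(\rho^*)^2},\qquad\Gamma=\frac{uW}\Sigma,\qquad p=u^2\log\frac t{1-t}-u\int_{x_i}^x\Gamma,$$
$$\theta_i=\frac1{1+e^{-p}},\qquad s=\theta_i(1-\theta_i),\qquad F^i=(1-\theta_i)f_0+\theta_if_1 .$$
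The weight $\theta_i$ tends uniformly to 0 as $t\to0$, and to 1 as $t\to1$. Since $\partial_x\theta_i=-su\Gamma$,
$$\rho^i:=\partial_xF^i=(1-\theta_i)\rho_0+\theta_i\rho_1+s\Sigma\Gamma^2\ \ge\ \max(\rho_*,s\Sigma).$$
Here we used $\rho^*+\Sigma\Gamma^2\ge\Sigma$.

Put
$$P=|\Gamma|\min(1,uAe^{-|p|}),\qquad G_i=\frac{\partial_tp}u\,P\ \ge\ 4uP .$$
Since $\Sigma\le uA\rho_*$ and $s\le e^{-|p|}$, we have $s\Sigma|\Gamma|\le P\rho^i$. We also have $|\partial_xs|\le su|\Gamma|$ and $|(\Sigma\Gamma^2)'|\le2u|\Gamma|\rho^*+k\rho^*$. Therefore
$$|\partial_tF^i|\le G_i\rho^i,\qquad|\partial_x\rho^i|\le2k\rho^i+4us\Sigma|\Gamma|\le(2k+G_i)\rho^i.\tag{16}$$
Next, $|W|\le|\Gamma|A\rho_*$ and $s|\Gamma|\le P$, so
$$|\rho^i-\rho_0|\le|W'|+su|W|\le A\rho_*(\hat\xi+G_i).\tag{17}$$

We claim that
$$\int_{J_i}\int_0^1G_i^2\,dt\,dx\le Cb_i.\tag{18}$$
By (15), $|\log\frac t{1-t}|\le|p|/u^2+C$. Hence $u^{-2}\partial_tp=\frac1{t(1-t)}\le Ce^{|p|/u^2}$. Changing variables from $t$ to $p$ gives
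$$\int_0^1G_i^2\,dt\le C\Gamma^2\int_{\mathbb R}e^{|p|/u^2}\min(1,uAe^{-|p|})^2\,dp\le C\Gamma^2\log(uA).$$
For the last step, split the integral at $|p|=\log(uA)$, and use $u\ge1$ and $\log4\le\log(uA)\le Cu^2$.

If $b_i\ge1$, then (18) follows from (15). If $b_i<1$, then $u\le2$, $\log(uA)\le C$ and $\Gamma^2\le4\hat\xi^2$. In that case (18) follows from (13).

**Step 3: gluing.** Set
$$F=\sum_i\chi_iF^i=f_0-\Big(\sum_i\chi_i\theta_i\Big)W .$$
This is a pointwise convex combination of $f_0$ and $f_1$. Its density is
$$\rho=\sum_i\chi_i\rho^i-\sum_i\chi_i'\theta_iW .$$
By (13) and (14), the second sum is at most $\rho_*/2$ in absolute value. So $\rho$ lies between $\frac12\sum_i\chi_i\rho^i$ and $\frac32\sum_i\chi_i\rho^i$. The stated density bounds follow from $\rho_*\le\rho^i\le\rho^*+u_iA\rho_*$, from (15), and from $u_i\le1+B/R$.

Finally,
$$\partial_x\rho=\sum_i\chi_i\partial_x\rho^i+2\sum_i\chi_i'(\rho^i-\rho_0)-\sum_i\chi_i''\theta_iW .$$
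Combining (13), (14), (16) and (17) gives
$$\frac{|\partial_tF|+|\partial_x\rho|}\rho\le C\Big(k+\hat\xi+\sum_i\mathbf 1_{J_i}G_i\Big).$$
By (18) and the bounded overlap of the arcs, the action is at most $CB/R$. Undoing the scaling proves the lemma. ∎

### 5.4 Completion of the proof

Let $F$ be as in Theorem 3. We make three successive approximations.

**The initial layer.** We use a device from [QRV, BLM]. Run the heat flow from $F_0$ for a time $\delta$, retrace it backwards to $F_0$, and then follow $F$. This gives a path $\hat F$ on $[0,T+2\delta]$ with density at least $\varepsilon$.

The heat flow is admissible, since its density $\rho^{\rm h}$ satisfies $\|\rho^{\rm h}_t\|_{L^2}^2=O(t^{-1/2})$ as $t\to0$. It has zero cost. By Lemma 8, applied to the heat flow and to $F$, the path $\hat F$ has finite action. Its cost is
$$I(F)+\int_0^\delta\!\!\int(\partial_x\log\rho^{\rm h})^2 .$$
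As $\delta\to0$, this tends to $I(F)$, and $\hat F\to F$ uniformly on $[0,T]$. Now fix $\delta$.

**Removing concentrations.** We select times with a maximal function, as in Lipschitz truncation [AF]. Let $e(t)$ be the action density of $\hat F$, extended by zero to $\mathbb R$. Let $\mathcal O_\lambda$ be the union of all open intervals $J$ with $\int_Je>\lambda|J|$. The weak maximal inequality gives
$$\lambda|\mathcal O_\lambda|\le C\int_{\{e>\lambda/2\}}e\,dt\to0\qquad(\lambda\to\infty).$$

Every $t\in(0,T+2\delta)\setminus\mathcal O_\lambda$ is a limit of times at which $e\le\lambda$. By continuity of the path and weak compactness in $H^1$, the profile $\hat F_t$ has a density satisfying
$$\int(\partial_x\log\rho_t)^2\le\lambda,\qquad\varepsilon\le\rho_t\le me^{\sqrt\lambda}.\tag{19}$$

Consider the components $(t_1,t_2)$ of $\mathcal O_\lambda$ that meet $[\delta,T+\delta]$. For large $\lambda$, their closures lie in $(\delta/2,T+2\delta)$. Their endpoints lie outside $\mathcal O_\lambda$. So (19) holds at the endpoints, and $\int_{t_1}^{t_2}e\le\lambda(t_2-t_1)$. With $R=\sqrt{t_2-t_1}$, Lemma 9 gives
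$$B:=B_R(\hat F_{t_1},\hat F_{t_2})\le C\lambda(t_2-t_1).$$
For large $\lambda$, Lemma 10 therefore applies to all these components. Replace $\hat F$ on each of them by its bridge.

The new path is continuous. It converges uniformly to $\hat F$ as $\lambda\to\infty$, because each bridge stays between its endpoints. On each component the modification vanishes at both ends. The time derivatives of the modifications are summable in $L^1$, because the densities of the bridges are uniformly bounded ($B/R\le C\lambda$) and their actions are summable. Hence no singular time derivative is created.

The cost increases by at most $C\lambda|\mathcal O_\lambda|$, which tends to 0. On $[\delta/8,T+\delta]$, the new density is bounded above and is at least $\varepsilon/2$.

**Smoothing.** Fix $\lambda$ and call the new path $G$. It is the heat flow on $[0,\delta/2]$. On $[\delta/8,T+\delta]$ its density is bounded, so $\partial_tG$ and $\partial_x^2G$ belong to $L^2$ there.

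Let $\zeta(t)\in[0,1]$ be smooth, equal to 0 for $t\le\delta/4$ and to 1 for $t\ge\delta/3$. For space-time mollifiers $\iota_n$, the paths
$$(1-\zeta)G+\zeta\,(G*\iota_n)$$
are regular on $[0,T]$ and converge uniformly to $G$. Their densities are at least $\varepsilon/2$ and converge in measure. Their images under $\partial_t-\partial_x^2$ converge in $L^2$. Hence their controls converge in $L^2$, and their costs converge.

A diagonal choice of $\delta$, $\lambda$ and $n$ proves Theorem 3. ∎

## 6. The lower bound

Let $F^N_0\to f$. We prove that, whenever $F_0=f$, $I(F)<\infty$ and $r>0$,
$$\liminf_N\frac1N\log\mathbb P(\|F^N-F\|_*<r)\ge-I(F).\tag{20}$$

### 6.1 Regular paths

Let $F$ be regular, and set $\phi=(\partial_tF-\partial_x^2F)/(2\rho^2)$. This function is smooth and vanishes near $t=0$.

**Claim.** If $G$ is admissible, $G_0=f$ and $I(G)\le J_\phi(G)$, then $G=F$.

By (1), the optimal control of $G$ is $-2\phi\,\partial_xG$. So $U=G-F$ is bounded and periodic, vanishes at $t=0$, and solves
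$$\partial_tU=\partial_x^2U+2\phi(\partial_xU)^2+4\phi\rho\,\partial_xU .$$
The coefficient $\phi\rho$ is bounded. Take $b=4\|\phi\|_\infty+1$. By (2) and Young's inequality,
$$\frac d{dt}\int\cosh(bU)\le-\frac{b^2}2\int\cosh(bU)(\partial_xU)^2+C\int|\sinh(bU)|\,|\partial_xU|\le C'\int(\cosh(bU)-1),$$
with constants depending on $F$. Gronwall's lemma gives $U=0$, which proves the claim.

Write $\Xi_N=\Xi_N(\phi;[0,T])$, so that $\mathbb Ee^{N\Xi_N}=1$. Since $\Xi_N\le C(1+\|F^N-F^N_0\|_*)$, Proposition 6 gives $\mathbb Ee^{2N\Xi_N}\le e^{C_3N}$ for some $C_3$ and all large $N$. Thus values of $\Xi_N$ outside $[-1,C_3+1]$ contribute at most $2e^{-N}$ to $\mathbb Ee^{N\Xi_N}$. By pigeonholing, there are $a_N\in[-1,C_3+1]$ such that
$$\mathcal E_N=\{|\Xi_N-a_N|\le1/N\}\qquad\text{satisfies}\qquad\mathbb P(\mathcal E_N)\ge\frac{e^{-Na_N}}{CN}.$$

Suppose (20) fails. Pass to a subsequence that realises the lower limit in (20) and along which $a_N\to a$. Proposition 7 produces a path $G$ with $G_0=f$ and $I(G)\le a\le J_\phi(G)$. By the claim $G=F$, and so $a=I(F)$.

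Since (20) fails, the events $\mathcal E_N\cap\{\|F^N-F\|_*\ge r\}$ still have probability at least $e^{-N(a+o(1))}$. Apply Proposition 7 and the claim to these events. The resulting limit equals $F$ and is also at distance at least $r$ from $F$. This contradiction proves (20) for regular paths.

### 6.2 General paths

By Theorem 3, (20) holds whenever the density is bounded below by a positive constant.

For general $F$, we mix with the stationary solution $\mathrm{id}(x)=x$. If $g$ is a control for $F$, then $g\rho/(\rho+\varepsilon)$ is a control for $F^\varepsilon=F+\varepsilon\,\mathrm{id}$. Hence $I(F^\varepsilon)\le I(F)$.

Let $G^N$ be the height process started from $X_i=i/N$, driven by the same clocks and uniform variables as $F^N$. The update rule is linear. So $F^N+\varepsilon G^N$ is again a KMP height process, and its initial states converge to $F^\varepsilon_0$. Moreover,
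$$\mathbb P(\|F^N-F\|_*<r)\ge\mathbb P\big(\|F^N+\varepsilon G^N-F^\varepsilon\|_*<r/2\big)-\mathbb P\big(\|G^N-\mathrm{id}\|_*\ge r/(2\varepsilon)\big).$$
The first term is at least $e^{-N(I(F)+o(1))}$. By Proposition 6, the second is at most $e^{-N(r/(2\varepsilon)-C)}$, with $C$ independent of $\varepsilon$. Choosing $\varepsilon$ small proves (20).

### 6.3 Compact level sets

Suppose $I(F^{(k)})\le a$ and $F^{(k)}_0\to f$. By (20), we can choose $N_k\uparrow\infty$ and deterministic initial states within $1/k$ of $F^{(k)}_0$ such that
$$\mathbb P\big(\|F^{N_k}-F^{(k)}\|_*<1/k\big)\ge e^{-N_k(a+1/k)}.$$
By Proposition 7, a subsequence of $F^{(k)}$ converges uniformly to a path $F$ with $I(F)\le a$. Thus $\{F:I(F)\le a,\ F_0\in\mathcal C\}$ is compact for every compact $\mathcal C\subset\mathcal H$. This completes the proof of Theorem 1. ∎

### 6.4 Proof of Corollary 2

Normalise the heights by $\int_0^1F^N_0=0$. Weak convergence of $\pi^N_0$ then implies convergence of $F^N_0$ in $\mathcal H$.

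Any pair $(\pi,g)$ in the definition of $\mathcal J$ lifts to an admissible path with control $g$: take the primitive of $\pi_t$ satisfying $\int_0^1F_t=-\int_0^t\int\rho g$. The contraction principle therefore proves the corollary for deterministic initial data. By Section 6.3, $\mathcal S(\pi_0)+\mathcal J(\pi)$ is a good rate function.

For random initial data, let $\Phi$ be bounded and continuous on path space. For a lattice measure $\gamma_N$, put $\Lambda_N(\gamma_N)=N^{-1}\log\mathbb E_{\gamma_N}e^{N\Phi(\pi^N)}$. By Varadhan's lemma, whenever $\gamma_N\to\gamma$,
$$\Lambda_N(\gamma_N)\to\Lambda(\gamma):=\sup_{\pi:\,\pi_0=\gamma}\big(\Phi(\pi)-\mathcal J(\pi)\big).$$
It follows that $\Lambda$ is continuous and that the convergence is uniform on compact sets. The functions $\Lambda_N$ are uniformly bounded. The initial laws are exponentially tight, because they satisfy an LDP with good rate function on a Polish space. A second application of Varadhan's lemma gives
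$$\frac1N\log\mathbb Ee^{N\Phi(\pi^N)}\to\sup_\pi\big(\Phi(\pi)-\mathcal S(\pi_0)-\mathcal J(\pi)\big).$$
On a Polish space, this Laplace principle with a good rate function implies the LDP [DE, Theorem 1.2.3]. ∎

## References

[AF] E. Acerbi, N. Fusco, Semicontinuity problems in the calculus of variations, *Arch. Rational Mech. Anal.* 86 (1984).

[BDGJL] L. Bertini, A. De Sole, D. Gabrielli, G. Jona-Lasinio, C. Landim, Macroscopic fluctuation theory, *Rev. Mod. Phys.* 87 (2015).

[BGL] L. Bertini, D. Gabrielli, J. L. Lebowitz, Large deviations for a stochastic model of heat flow, *J. Stat. Phys.* 121 (2005).

[BL] A. Bouley, C. Landim, Dynamical large deviations for boundary driven gradient symmetric exclusion processes in mild contact with reservoirs, arXiv preprint (2024).

[BLM] L. Bertini, C. Landim, M. Mourragui, Dynamical large deviations for the boundary driven weakly asymmetric exclusion process, *Ann. Probab.* 37 (2009).

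[BSM] E. Bettelheim, N. R. Smith, B. Meerson, Full statistics of nonstationary heat transfer in the Kipnis–Marchioro–Presutti model, *J. Stat. Mech.* (2022), 093103.

[DE] P. Dupuis, R. S. Ellis, *A Weak Convergence Approach to the Theory of Large Deviations*, Wiley, 1997.

[FF] P. A. Ferrari, L. R. G. Fontes, Fluctuations of a surface submitted to a random average process, *Electron. J. Probab.* 3 (1998).

[FG] B. Fehrman, B. Gess, Non-equilibrium large deviations and parabolic-hyperbolic PDE with irregular drift, *Invent. Math.* 234 (2023).

[FGH] B. Fehrman, B. Gess, D. Heydecker, Matching large deviation bounds of the zero-range process in the whole space, arXiv:2507.23452.

[H] D. Heydecker, Pathological large deviations of the KMP process in dimension $d\ge2$, arXiv:2605.26652.

[KL] C. Kipnis, C. Landim, *Scaling Limits of Interacting Particle Systems*, Springer, 1999.

[KMP] C. Kipnis, C. Marchioro, E. Presutti, Heat flow in an exactly solvable model, *J. Stat. Phys.* 27 (1982).

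[KOV] C. Kipnis, S. Olla, S. R. S. Varadhan, Hydrodynamics and large deviation for simple exclusion processes, *Comm. Pure Appl. Math.* 42 (1989).

[PRV] M. A. Peletier, F. Redig, K. Vafayi, Large deviations in stochastic heat-conduction processes provide a gradient-flow structure for heat conduction, *J. Math. Phys.* 55 (2014).

[QRV] J. Quastel, F. Rezakhanlou, S. R. S. Varadhan, Large deviations for the symmetric simple exclusion process in dimensions $d\ge3$, *Probab. Theory Related Fields* 113 (1999).
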